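\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\gr}{gr}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\EE}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\At}{\widetilde A_2}

\begin{document}

\title{Geometric superrigidity and non-linearity\\ of lattices in $\At$-buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
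\maketitle

\begin{abstract}
Let $X$ be a locally finite $\At$-building, possibly exotic, and let $\Gamma$ be a lattice of $X$, possibly non-uniform. We prove that if $\Gamma$ acts without a fixed point on a complete CAT($0$) space $Y$, then a rescaled limit of $Y$ contains an equivariant, exactly homothetic copy of $X$. If the action is not evanescent, the copy lies in $Y$ itself. Nothing is assumed about the dimension or the local structure of $Y$. This strengthens the non-linearity theorem of Bader, Caprace and L\'ecureux, which we recover without cocompactness and extend to non-commutative coefficients. The proof rests on a sharp Poincar\'e inequality for maps from a finite projective plane to an arbitrary CAT($0$) space, predicted by Pansu, and on the determination of its equality case.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{On which CAT($0$) spaces does an $\At$-lattice act?}

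Throughout, $X$ is a thick, locally finite building of type $\At$ and of order $q\ge 2$. It carries the CAT($0$) metric in which edges have length $1$. A \textbf{lattice} of $X$ is a discrete subgroup $\Gamma\le\Aut(X)$ such that $\sum 1/|\Gamma_x|<\infty$, where $x$ runs over representatives of the orbits of vertices. The building is \textbf{exotic} if it is not the Bruhat--Tits building of $\PGL_3(D)$ for a finite-dimensional division algebra $D$ over a local field. Equivalently, its projective plane at infinity is not Moufang \cite[Chapter 28]{Wei}.

Bader, Caprace and L\'ecureux proved that if $X$ is exotic and $\Gamma$ is cocompact, then all finite-dimensional representations of $\Gamma$ over commutative rings have finite image \cite[Theorem 1.1]{BCL}. The core of that theorem is a fixed point property for algebraic actions on symmetric spaces and Bruhat--Tits buildings. It is natural to ask about all other spaces of non-positive curvature. Our main result says that the action on $X$ is the only obstruction to a fixed point.

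A map is a \textbf{homothety} if it multiplies all distances by the same positive constant. A \textbf{rescaled limit} of a metric space $(Y,d)$ is an ultralimit of pointed spaces $(Y,\lambda_kd,y_k)$ with $\lambda_k\ge1$. Following Monod \cite{Mon}, an isometric action of a finitely generated group is \textbf{evanescent} if the generators have bounded displacement on some unbounded set. On a proper CAT($0$) space this means that there is a fixed point at infinity. Lattices of $X$ are finitely generated by Lemma~\ref{lem:gap}.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a lattice of $X$ acting by isometries, without a fixed point, on a complete CAT($0$) space $Y$.
\begin{enumerate}[(i)]
\item If the action is not evanescent, then there is a $\Gamma$-equivariant homothety $X\to Y$.
\item In all cases, the action induces an action on some rescaled limit $Y'$ of $Y$ for which there is a $\Gamma$-equivariant homothety $X\to Y'$.
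\end{enumerate}
\end{theorem}

Since $\Gamma$ has no fixed point in $X$, the following criterion is immediate.

\begin{corollary}
Let $\mathcal C$ be a class of complete CAT($0$) spaces which is closed under isometry, rescaling, ultralimits and passing to closed convex subsets. Then every isometric action of $\Gamma$ on a member of $\mathcal C$ has a fixed point if and only if $X\notin\mathcal C$.
\end{corollary}

For homomorphisms to CAT($0$) groups, no limit is needed.

\begin{corollary}\label{cor:groups}
Let $\Lambda$ be a group acting properly and cocompactly on a proper CAT($0$) space $Y$. For every homomorphism $\rho\colon\Gamma\to\Lambda$ with infinite image, there is a $\rho$-equivariant homothety $X\to Y$. In particular $\rho$ is injective.
\end{corollary}

Applied to spaces of norms, Theorem~\ref{thm:main} gives the following. The cocompact case of (a) is \cite[Theorem 1.1]{BCL}.

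\begin{theorem}\label{thm:nonlinear}
Let $\Gamma$ be a lattice of an exotic $\At$-building and let $n\ge1$. If $D$ is any division ring with a non-archimedean absolute value, then every homomorphism $\Gamma\to\GL_n(D)$ has bounded image. Moreover, every homomorphism $\Gamma\to\GL_n(R)$ has finite image in each of the following cases.
\begin{enumerate}[(a)]
\item $R$ is a commutative unital ring.
\item $R$ is an Ore domain and an algebra over a field, with an exhaustive algebra filtration $R_0\subset R_1\subset\cdots$ by finite-dimensional subspaces such that $\gr R$ is a domain.
\end{enumerate}
\end{theorem}

Case (b) covers Weyl algebras, enveloping algebras of finite-dimensional Lie algebras and quantum affine spaces, in any characteristic.

\subsection{Proof ingredients}

We use discrete harmonic maps. The method requires a Poincar\'e inequality on the links of $X$. Because the identity map of $X$ is harmonic, nothing less than the optimal constant will do, and one also needs to know when equality holds.

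We identify a projective plane $\Pi$ with its incidence graph. The \textbf{star} over $\Pi$ is the simplicial cone over that graph, made of equilateral triangles of side $1$. The symbol $\EE$ denotes a uniform average.

\begin{theorem}\label{thm:poincare}
Let $\Pi$ be a finite projective plane with vertex set $V$, let $Y$ be a complete CAT($0$) space, and let $f\colon V\to Y$ be a map with barycenter $o$. Then
\[
\EE_{x}\,d(o,f(x))^2\ \le\ \EE_{x\sim x'}\,d(f(x),f(x'))^2 .
\]
If equality holds, then either $f$ is constant, or $f$ extends to a homothety from the star over $\Pi$ to $Y$ which sends the apex to $o$.
\end{theorem}

\paragraph*{The inequality.}
In a Hilbert space one would iterate conditional expectations. This fails here, since barycenters in a CAT($0$) space are not associative. We replace it by a network of auxiliary points, one for each vertex and one for each edge of $\Pi$, each in equilibrium with respect to the appropriate neighbours. A Gauss--Bonnet type count bounds the defect of the inequality by a sum of curvature terms at these points, and equilibrium makes each term non-positive on average.

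\paragraph*{The equality case.}
Choose a line at infinity in $\Pi$. We degenerate the target until the equilibrium conditions attached to all pairs of slopes hold at once. At that point a second family of hexagons, which avoids the line at infinity, yields an inequality opposite to the obvious one. This forces opposite vertices to have antipodal images.

\paragraph*{Non-uniform lattices.}
When $\Gamma$ is not cocompact, it is not clear that an equivariant map of finite energy exists. We construct one by repeatedly improving the tail of the distribution of edge lengths.

\subsection{A review of earlier rigidity results}

The combinatorial Bochner formula goes back to Garland \cite{Gar}. Pansu \cite{Pan98} and \.Zuk \cite{Zuk} used it to prove property (T) for cocompact $\At$-lattices. Its non-linear version is due to Wang \cite{Wan}, Gromov \cite{Gro} and Izeki--Nayatani \cite{IN}; see \cite{DM} for a continuous counterpart. These works deduce rigidity from a lower bound on a non-linear spectral gap $\lambda(\Pi,Y)$ of the links. In their normalization, Theorem~\ref{thm:poincare} says that $\lambda(\Pi,Y)\ge\frac12$. Pansu computed a variant of this gap for the planes over prime fields, and suggested the value $\frac12$ for general CAT($0$) targets \cite[after Corollaire 65]{Pan}. The scaling argument in \S\ref{sec:super} is a standard one, see \cite{Gro,Sha}.

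Superrigidity with general CAT($0$) targets was proved for irreducible cocompact lattices in products by Monod \cite{Mon} and Gelander--Karlsson--Margulis \cite{GKM}. For non-uniform arithmetic lattices, the integrability needed in such arguments was established by Shalom \cite{Sha}.

For cocompact lattices of exotic buildings, the ergodic methods of \cite{BCL} have led to normal subgroup theorems \cite{BFL,LW}. L\'ecureux and Witzel also obtain non-linearity in types $\widetilde C_2$ and $\widetilde G_2$ under an assumption on the projectivity group \cite[Theorem F]{LW}. Titz Mite and Witzel \cite{TW} have constructed $\widetilde C_2$-lattices that are not residually finite. We treat only type $\At$, and we do not settle the conjecture \cite[Conjecture 1.5]{BCL} that exotic $\At$-lattices are virtually simple.

\subsection{Structure of the paper}

In \S\ref{sec:cones} we set up a calculus on CAT($0$) cones. In \S\ref{sec:hexagons} we study the hexagons through one vertex of a projective plane, and in \S\ref{sec:poincare} we deduce Theorem~\ref{thm:poincare}. Maps of finite energy are constructed in \S\ref{sec:energy}. Theorem~\ref{thm:main} and Corollary~\ref{cor:groups} are proved in \S\ref{sec:super}, and Theorem~\ref{thm:nonlinear} in \S\ref{sec:nonlinear}.

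\section{CAT($0$) cones}\label{sec:cones}

This section fixes notation and records three elementary lemmas. We refer to \cite{BH} for CAT($0$) geometry and to \cite{Stu} for barycenters.

\subsection{Inner products and resultants}

By a \textbf{cone} we mean the Euclidean cone $C$ over a complete CAT($1$) space. Its apex is $0$. We write $|u|=d(0,u)$ and
\[
2\ip uv=|u|^2+|v|^2-d(u,v)^2 ,
\]
and we let $u+v$ be twice the midpoint of $[u,v]$. Two vectors lie in a flat sector, so
\[
|u+v|^2=|u|^2+2\ip uv+|v|^2,\qquad \ip u{u+v}=|u|^2+\ip uv .
\]
The function $\ip w\cdot$ is $-|w|$ times a Busemann function. It is therefore $|w|$-Lipschitz and concave, and
\begin{equation}\label{eq:concave}
\ip w{u+v}\ge\ip wu+\ip wv .
\end{equation}
An ultralimit of cones based at their apexes is a cone.

For a point $y$ of a complete CAT($0$) space $Y$, the completed tangent cone $T_yY$ is a cone. The map $\log_y\colon Y\to T_yY$ is $1$-Lipschitz and preserves distances to $y$. By the first variation formula, the derivative of $d(\cdot,z)^2$ at $y$ in the direction $w$ is $-2\ip w{\log_yz}$.

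All measures on cones are positive and finitely supported. We put
\[
\ip w\mu=\int\ip wu\,d\mu(u),\qquad \ip\mu\nu=\int\ip u\nu\,d\mu(u).
\]

\begin{lemma}\label{lem:res}
For each measure $\mu$ on $C$ there is a unique vector $a$ such that $\ip a\mu=|a|^2$ and $\ip w\mu\le\ip wa$ for all $w\in C$.
\end{lemma}

\begin{proof}
The function $\Phi(w)=|w|^2-2\ip w\mu$ is strongly convex. It has a minimizer $a$, and $\Phi(w)\ge\Phi(a)+d(w,a)^2$. Scaling $a$ gives $\ip a\mu=|a|^2$, and the inequality then reads $\ip w\mu\le\ip wa$. Conversely, a vector with the two stated properties minimizes $\Phi$.
\end{proof}

We call $a$ the \textbf{resultant} of $\mu$ and denote it by $\res(\mu)$. The measure is \textbf{balanced} if $\res(\mu)=0$, that is, if $\ip w\mu\le0$ for all $w$. A sum of balanced measures is balanced.

\begin{lemma}\label{lem:cross}
Let $\mu,\nu$ be measures on $C$ and let $b=\res(\mu+\nu)$. Then $\ip\mu\nu\le|b|^2/4$. If equality holds, then $\res(\mu)=\res(\nu)=b/2$.
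\end{lemma}

\begin{proof}
With $a=\res(\mu)$ we have
\[
\ip\mu\nu\le\ip a\nu=\ip a{\mu+\nu}-|a|^2\le\ip ab-|a|^2=|b|^2/4-d(a,b/2)^2 .
\]
The roles of $\mu$ and $\nu$ are symmetric.
\end{proof}

\subsection{Degenerations}

For $y\in C\setminus\{0\}$, the tangent cone splits as $T_yC=\RR\times C'$, where $\RR$ is the radial direction. Let $\pi_y\colon C\to T_yC$ be the map $\log_y$ followed by the translation by $(|y|,0)$. The first coordinate of $\pi_yu$ is $\ip yu/|y|$. We let $\pi_0$ be the identity of $C=T_0C$.

\begin{lemma}\label{lem:pi}
Let $y,z,u,v\in C$.
\begin{enumerate}[(i)]
\item We have $|\pi_yu|=|u|$ and $\ip{\pi_yu}{\pi_yv}\ge\ip uv$.
\item The derivative of $\ip\cdot u$ at $y$ in the direction $w$ is $\ip w{\pi_yu}$.
\item We have $\ip{\pi_yu}{\log_yz}+\ip{\pi_zu}{\log_zy}\ge0$.
\item If $\mu$ is balanced and $\ip y\mu=0$, then $(\pi_y)_*\mu$ is balanced.
\end{enumerate}
\end{lemma}

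\begin{proof}
The norm of $\pi_yu$ is computed in the flat sector spanned by $y$ and $u$. Since $\pi_y$ is $1$-Lipschitz, (i) follows. Assertion (ii) is the first variation formula applied to the definition of the inner product. By (ii) and concavity, $\ip{\pi_yu}{\log_yz}\ge\ip zu-\ip yu$, and adding the symmetric inequality gives (iii). In (iv), the function $\ip\cdot\mu$ is maximal at $y$, so its derivatives there are non-positive.
\end{proof}

\section{Hexagons through a vertex}\label{sec:hexagons}

In this section and the next, $\Pi$ is a projective plane of order $q\ge2$ with vertex set $V$. Two vertices at distance $3$ are \textbf{opposite}; each vertex has $q^2$ opposites. A \textbf{hexagon} is an embedded cycle $(x_i)_{i\in\ZZ/6\ZZ}$. Given a map $g$ from $V$ to a cone and a hexagon, we write $g_i=g(x_i)$ and
\[
Q(g)=\sum_i\big(2\ip{g_i}{g_{i+1}}-|g_i|^2\big)=\sum_i\big(|g_i|^2-d(g_i,g_{i+1})^2\big).
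\]
We say that $g$ is \textbf{poised at} $x$ if the measure
\[
m_x=\delta_{g(x)}+q^{-2}\sum_{x'\text{ opposite }x}\delta_{g(x')}
\]
is balanced. Our goal is to bound the average of $Q$ for poised maps and to analyse equality.

\subsection{The basic inequality}

Fix a vertex $x_0$ and two distinct neighbours $x_1,x_{-1}$. In a uniformly random hexagon extending this path, $x_2$ and $x_{-2}$ are independent, and $x_3$ is uniform among the opposites of $x_0$. In this subsection $\EE$ denotes the average over these $q^2$ hexagons. Set
\begin{equation}\label{eq:munu}
\mu=\delta_{g_1}+\law(g_{-2}),\qquad \nu=\delta_{g_{-1}}+\law(g_2),\qquad b=\res(\mu+\nu).
\end{equation}

\begin{lemma}\label{lem:poised}
If $g$ is poised at $x_0$, then $\EE\,Q(g)\le0$. If equality holds, then $\ip b{m_{x_0}}=0$, and moreover:
\begin{enumerate}[(i)]
\item If $b=0$, then $g_0=g_1+g_{-1}$ and $g_3=g_2+g_{-2}$ for each of the hexagons, the measures $\mu$ and $\nu$ are balanced, and $\ip u\nu=0$ for all $u$ in the support of $\mu$.
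\item If the cone is $\RR$, then $g_3=g_2+g_{-2}-b/2$ for each of the hexagons.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa=d(g_1+g_{-1},g_0)$ and $\kappa'=d(g_2+g_{-2},g_3)$. By \eqref{eq:concave},
\[
2\ip{g_0}{g_1}+2\ip{g_0}{g_{-1}}-|g_0|^2-|g_1|^2-|g_{-1}|^2\le 2\ip{g_1}{g_{-1}}-\kappa^2 ,
\]
and the same holds for $g_3,g_2,g_{-2}$ with $\kappa'$. By independence,
\[
\ip\mu\nu=\EE\big[\ip{g_1}{g_{-1}}+\ip{g_1}{g_2}+\ip{g_{-2}}{g_{-1}}+\ip{g_{-2}}{g_2}\big].
\]
Hence
\begin{equation}\label{eq:one}
\EE\,Q(g)\le2\ip\mu\nu-\kappa^2-\EE[\kappa'^2].
\end{equation}
Using \eqref{eq:concave} again, together with the Lipschitz property of $\ip b\cdot$, we get
\begin{equation}\label{eq:two}
|b|^2=\ip b{\mu+\nu}\le\ip b{g_1+g_{-1}}+\EE\ip b{g_2+g_{-2}}\le\ip b{m_{x_0}}+|b|(\kappa+\EE\kappa').
\end{equation}
As $\ip b{m_{x_0}}\le0$, it follows that $|b|\le\kappa+\EE\kappa'$. Lemma~\ref{lem:cross} now gives
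\begin{equation}\label{eq:three}
2\ip\mu\nu\le\tfrac12|b|^2\le\tfrac12(\kappa+\EE\kappa')^2\le\kappa^2+\EE[\kappa'^2].
\end{equation}
With \eqref{eq:one}, this proves the inequality.

If $\EE\,Q(g)=0$, then equality holds throughout \eqref{eq:three}. Thus $\kappa=\kappa'=|b|/2$ for each hexagon. It follows that $\ip b{m_{x_0}}=0$ and that equality holds throughout \eqref{eq:two}. When the cone is $\RR$, this gives (ii). When $b=0$, we get $\kappa=\kappa'=0$ and $\ip\mu\nu=0$, so $\mu$ and $\nu$ are balanced by Lemma~\ref{lem:cross}. The numbers $\ip u\nu$ are then non-positive with $\mu$-integral zero, which proves (i).
\end{proof}

\subsection{Equality for all pairs of slopes}

Let $Q_x(g)$ be the average of $Q(g)$ over all hexagons with $x_0=x$. The \textbf{excess} of $g$ at $x$ is
\[
\exc_x(g)=\EE_{x'\text{ opposite }x}\,|g(x')|^2-|g(x)|^2 .
\]

\begin{proposition}\label{prop:rigid}
If $g$ is poised at $x$ and $Q_x(g)=0$, then $\exc_x(g)\le0$.
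\end{proposition}

\begin{proof}
By duality we may view $x$ as the line at infinity of an affine plane. Its neighbours are the $q+1$ slopes $s$, the vertices at distance $2$ are the affine lines $l$, and its opposites are the affine points $p$. Call a map from $V$ to a cone \emph{extremal} if it satisfies the two hypotheses. For an extremal map, equality holds in Lemma~\ref{lem:poised} for every pair $(x_1,x_{-1})$ of distinct slopes.

\medskip\noindent\emph{Step 1: a real-valued extremal map $\varphi$ has excess zero.}
Given a slope $s$, choose two other slopes $s',s''$. By Lemma~\ref{lem:poised}(ii), $\varphi(p)$ is the sum of a function of the line $ps'$ and a function of the line $ps''$. Therefore the mean of $\varphi$ over the affine points of any line of slope $s$ equals its mean $M$ over all affine points. Summing over the lines through $p$ gives $(q+1)qM=q\varphi(p)+q^2M$, so $\varphi(p)=M$. Since $\varphi$ is poised, $\varphi(x)=-M$.

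\medskip\noindent\emph{Step 2: reduction to the case where $b=0$ for all pairs of slopes.}
Suppose that some extremal map has excess $\eps>0$. Among all extremal maps of excess $\eps$, with values in all cones, choose $g$ minimizing $\sum_{v\in V}|g(v)|^2$. Such a map is obtained as an ultralimit of a minimizing sequence.

Assume that $b\ne0$ for some pair of slopes. Since $\ip b{m_x}=0$, Lemma~\ref{lem:pi} shows that the map
\[
\pi_b\circ g=(\varphi,g')\colon V\to\RR\times C'
\]
is poised at $x$, has excess $\eps$, and satisfies $Q_x(\varphi)+Q_x(g')\ge Q_x(g)=0$. Both components are poised at $x$, so both are extremal by Lemma~\ref{lem:poised}. By Step 1, $g'$ has excess $\eps$. But $\varphi$ is not identically zero, because $\ip b{\mu+\nu}=|b|^2>0$. This contradicts minimality.

\medskip\noindent\emph{Step 3: hexagons avoiding the line at infinity.}
Lemma~\ref{lem:poised}(i) now applies to all pairs of slopes. Put
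\[
A=\EE|g(s)|^2,\qquad B=\EE|g(l)|^2,\qquad k=\EE\ip{g(s)}{g(l)},
\]
where in the last average $s$ is the slope of $l$. Averaging the relations $\ip{g_1}\nu=0$ and $\ip{g_{-2}}\nu=0$ gives
\[
\EE\ip{g(s)}{g(s')}=-k,\qquad \EE\ip{g(l)}{g(l')}=-k,
\]
where $s\neq s'$ and $l,l'$ are not parallel. We also have $g(x)=g(s)+g(s')$ and $g(l\cap l')=g(l)+g(l')$. Consequently
\begin{equation}\label{eq:gram}
|g(x)|^2=2A-2k,\qquad\EE|g(p)|^2=2B-2k,\qquad\EE_{p\in l}\ip{g(l)}{g(p)}=B-k .
\end{equation}
In particular $\eps=2(B-A)$.

The opposites of a slope $s$ are the affine lines with another slope. So $m_s$ is the average of the measures $\mu$ of \eqref{eq:munu} with $x_1=s$, and these are balanced. Thus $g$ is poised at every slope. Apply Lemma~\ref{lem:poised} at $s$, taking as neighbours two distinct affine lines $l,l'$ of slope $s$, and average over $s,l,l'$. The hexagons involved are $(s,l,p,pp',p',l')$ with $p\in l$ and $p'\in l'$. Each of the four affine flags in such a hexagon is uniformly distributed. By \eqref{eq:gram},
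\[
0\ \ge\ 4k+8(B-k)-A-3B-2(2B-2k)\ =\ B-A .
\]
This contradicts $\eps>0$.
\end{proof}

\section{The Poincar\'e inequality}\label{sec:poincare}

The goal of this section is to prove Theorem~\ref{thm:poincare}. Let $C=T_oY$ and $g=\log_o\circ f$. Since $o$ is the barycenter, the measure $\sum_x\delta_{g(x)}$ is balanced. Averaging over all hexagons,
\begin{equation}\label{eq:reduce}
\EE_x\,d(o,f(x))^2-\EE_{x\sim x'}\,d(f(x),f(x'))^2\le\tfrac16\,\EE\,Q(g).
\end{equation}
We shall bound the right-hand side by building, for each vertex, a map poised at that vertex.

\subsection{An auxiliary network}

Let $0<\eta\le1$. The symbols $O(1)$ and $o(1)$ refer to $\eta\to0$. Let $y\colon V\to C$ minimize the strongly convex function
\[
\Phi(y)=\sum_{x\in V}\Big(\tfrac12\,\EE_{x'\text{ opposite }x}\,d(y(x),y(x'))^2+\eta|y(x)|^2-2\ip{g(x)}{y(x)}\Big).
\]
Let $R$ be the diameter of $y(V)$. Comparing all the $y(x)$ with one of them and using balance, we get $\sum\ip{g(x)}{y(x)}\le R\sum|g(x)|$. The opposition graph on $V$ is connected, and $\Phi(y)\le\Phi(0)=0$. Hence $cR^2+\eta\sum|y(x)|^2\le2R\sum|g(x)|$ for some $c>0$ depending only on $q$. It follows that
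\[
R=O(1),\qquad\eta|y(x)|=o(1).
\]

Next, let $\{x_1,x_2\}$ be an edge. In a uniformly random non-backtracking path $(x_0,x_1,x_2,x_3)$ extending it, $x_0$ and $x_3$ are independent. Let $h(x_1,x_2)=h(x_2,x_1)$ be the point $h\in C$ minimizing
\[
\EE\,d(h,y(x_0))^2+\EE\,d(h,y(x_3))^2-2\ip{g(x_1)}h-2\ip{g(x_2)}h .
\]
It lies at distance $O(1)$ from $y(V)$.

For $x\in V$ we define a map $D_x\colon V\to T_{y(x)}C$. For any non-backtracking path $(x,x_1,x_2,x_3)$, set
\[
D_x(x_1)=\pi_{y(x)}g(x_1),\qquad D_x(x_2)=\log_{y(x)}h(x_1,x_2),\qquad D_x(x_3)=\log_{y(x)}y(x_3).
\]
This is well defined, as $x$ and $x_2$ determine $x_1$. Finally, let $D_x(x)$ be the translate of $\pi_{y(x)}g(x)$ by $-\eta|y(x)|$ along the radial factor. If $y(x)=0$ there is no translation. Thus $D_x(x)$ is at distance $o(1)$ from $\pi_{y(x)}g(x)$, and all values of $D_x$ have norm $O(1)$.

By Lemma~\ref{lem:pi}(ii), the first variation of $\Phi$ in the variable $y(x)$ says exactly that $D_x$ is poised at $x$. So Lemma~\ref{lem:poised} gives
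\begin{equation}\label{eq:Dx}
Q_x(D_x)\le0 .
\end{equation}

\begin{lemma}\label{lem:GB}
We have $\EE\,Q(g)\le2\,\EE_x\,Q_x(D_x)+o(1)$.
\end{lemma}

\begin{proof}
For a non-backtracking path $(x_0,x_1,x_2,x_3)$ and a map $u$ from $V$ to a cone, put
\[
P(u)=2\ip{u_0}{u_1}+2\ip{u_1}{u_2}+2\ip{u_2}{u_3}-\tfrac12|u_0|^2-|u_1|^2-|u_2|^2-\tfrac12|u_3|^2 .
\]
This is invariant under reversing the path, and $Q$ is the sum of $P$ over the two halves of a hexagon. Write $y=y(x_0)$, $z=y(x_3)$, $h=h(x_1,x_2)$, and
\[
I=\ip{\pi_hg_1}{\pi_hg_2}+\ip{\pi_hg_1}{\log_hy}+\ip{\log_hz}{\pi_hg_2}+\ip{\log_hz}{\log_hy}.
\]
Given the edge $\{x_1,x_2\}$, the average of $I$ is $\ip\mu\nu$, where $\mu=\delta_{\pi_hg_1}+\law(\log_hz)$ and $\nu=\delta_{\pi_hg_2}+\law(\log_hy)$. The first variation at $h$ says that $\mu+\nu$ is balanced. Hence $\EE I\le0$ by Lemma~\ref{lem:cross}.

The sum $P(D_{x_0})+P(D_{x_3})+2I$ involves ten inner products, each with coefficient $2$. We bound them in three groups. By Lemma~\ref{lem:pi}(i),
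\[
\ip{D_{x_0}(x_0)}{\pi_yg_1}+\ip{\pi_hg_1}{\pi_hg_2}+\ip{\pi_zg_2}{D_{x_3}(x_3)}\ge\ip{g_0}{g_1}+\ip{g_1}{g_2}+\ip{g_2}{g_3}-o(1).
\]
By Lemma~\ref{lem:pi}(iii),
\[
\ip{\pi_yg_1}{\log_yh}+\ip{\pi_hg_1}{\log_hy}+\ip{\pi_zg_2}{\log_zh}+\ip{\pi_hg_2}{\log_hz}\ge0 .
\]
Since the logarithms are $1$-Lipschitz,
\begin{multline*}
2\ip{\log_yh}{\log_yz}+2\ip{\log_zh}{\log_zy}+2\ip{\log_hy}{\log_hz}\\
\ge d(y,h)^2+d(z,h)^2+d(y,z)^2 .
\end{multline*}
The squared norms subtracted in $P(D_{x_0})+P(D_{x_3})$ add up to
\[
\tfrac12|g_0|^2+|g_1|^2+|g_2|^2+\tfrac12|g_3|^2+d(y,h)^2+d(z,h)^2+d(y,z)^2+o(1).
\]
Therefore $P(g)\le P(D_{x_0})+P(D_{x_3})+2I+o(1)$. Averaging over all paths gives the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:poincare}}

By \eqref{eq:Dx} and Lemma~\ref{lem:GB} we have $\EE\,Q(g)\le0$. In view of \eqref{eq:reduce}, this proves the inequality.

Assume now that equality holds. Then $\EE\,Q(g)=0$, and $\log_o$ preserves the distance between the images of adjacent vertices. By \eqref{eq:Dx} and Lemma~\ref{lem:GB}, $Q_x(D_x)\to0$ for every $x$. We take limits as $\eta\to0$ along an ultrafilter. The limit $\overline D_x$ of $D_x$ takes values in a cone and satisfies the hypotheses of Proposition~\ref{prop:rigid}.

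Put $t=\overline D_x(x)$ and $\zeta=\overline D_x(x')$, where $x'$ is opposite $x$. As $\overline D_x$ is poised, $\EE\ip t\zeta\le-|t|^2$. Proposition~\ref{prop:rigid} yields
\[
\EE|t+\zeta|^2\le\EE|\zeta|^2-|t|^2\le0 .
\]
So $t+\zeta=0$ for every $x'$. Writing $y=y(x)$ and $z=y(x')$, this means that
\[
d(y,z)\to|g(x)|,\qquad\ip{\pi_yg(x)}{\log_yz}\to-|g(x)|^2 .
\]
The same holds with $x$ and $x'$ exchanged. Since the opposition graph is connected, $|g|$ is a constant $r$. If $r=0$ then $f$ is constant, so let $r>0$. By Lemma~\ref{lem:pi}(iii),
\[
\ip{\pi_yg(x')}{\log_yz}\ge-\ip{\pi_zg(x')}{\log_zy}\to r^2 .
\]
Hence the distance between $\pi_yg(x')$ and $\log_yz$ tends to $0$, and
\[
\ip{g(x)}{g(x')}\le\ip{\pi_yg(x)}{\pi_yg(x')}\to-r^2 .
\]
Thus opposite vertices are seen from $o$ at angle $\pi$.

Along any non-backtracking path of length $3$, the three angles at $o$ therefore add up to at least $\pi$. The sum of their cosines is then at most $3/2$, with equality only if all three equal $\pi/3$. Since $\EE\,Q(g)=0$ says that the mean cosine is $1/2$, every edge subtends the angle $\pi/3$.

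Give the edges of $\Pi$ length $\pi/3$. The induced map from $\Pi$ to the space of directions at $o$ is locally isometric. It is isometric, because $\Pi$ has diameter $\pi$ and local geodesics of length at most $\pi$ in a CAT($1$) space are geodesics. For each edge $\{x,x'\}$, the triangle $(o,f(x),f(x'))$ has three sides of length $r$ and angle $\pi/3$ at $o$, so it is flat \cite[II.2.9]{BH}. Hence $f$ extends to an $r$-Lipschitz map on the star. The composition of this extension with the $1$-Lipschitz map $\log_o$ multiplies distances by $r$. So does the extension itself. \qed

\section{Maps of finite energy}\label{sec:energy}

Let $\Gamma$ be a lattice of $X$. Let $\sigma$ be the probability measure on $\Gamma\backslash X^{(0)}$ giving the orbit of $x$ a mass proportional to $1/|\Gamma_x|$. Orbits of chambers are weighted in the same way. The \textbf{energy} of an equivariant map $f\colon X^{(0)}\to Y$ is
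\[
E(f)=\int\EE_{x'\sim x}\,d(f(x),f(x'))^2\,d\sigma(x).
\]
Equivariant maps exist, since finite groups have fixed points in $Y$. This section is devoted to the following statement, which is obvious when $\Gamma$ is cocompact.

\begin{proposition}\label{prop:finite}
For every isometric action of $\Gamma$ on a complete CAT($0$) space $Y$, there is an equivariant map of finite energy.
\end{proposition}

We may assume that $\Gamma$ preserves types. Indeed, if $f$ has finite energy for the type-preserving subgroup $\Gamma_0$, then the pointwise barycenter of the maps $\gamma f\gamma^{-1}$, for $\gamma\in\Gamma/\Gamma_0$, has finite energy for $\Gamma$.

\subsection{Spectral gap}

Let $\omega_1,\omega_2$ be the fundamental coweights. For $\lambda=i\omega_1+j\omega_2$ with $i,j\ge0$, put $|\lambda|=i+j$. Let $V_\lambda(x)$ be the set of vertices at vector distance $\lambda$ from $x$, and let $A_\lambda$ be the operator of averaging over these sets. It preserves $\sigma$-integrals. The next lemma is the Garland--Pansu--\.Zuk argument, which does not need cocompactness.

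\begin{lemma}\label{lem:gap}
The group $\Gamma$ has property (T), and hence is finitely generated. Moreover, there are constants $K$ and $\theta<1$ such that for every $\Gamma$-invariant set of vertices $Z$ and every $\lambda$,
\[
A_\lambda1_Z\le3\sigma(Z)+\psi\quad\text{for some $\psi$ with}\quad\|\psi\|_2^2\le K\theta^{|\lambda|}\sigma(Z).
\]
\end{lemma}

\begin{proof}
Given a unitary representation of $\Gamma$, consider the Hilbert space of square-integrable equivariant maps on the set of chambers. For $i=0,1,2$, let $P_i$ be the orthogonal projection given by averaging over $i$-panels. Put $L_i=1-P_i$ and $L=L_0+L_1+L_2$.

On the flags of a projective plane of order $q$, the eigenvalues of $P_i+P_j$ are $2$, $1\pm c$ and $0$, where $c=\sqrt q/(q+1)<1/2$. Hence $L_iL_j+L_jL_i\ge-c(L_i+L_j)$, and so $L^2\ge(1-2c)L$. The kernel of $L$ consists of the constant maps with an invariant value. A sequence of almost invariant unit vectors gives, by projecting to the vectors fixed by the stabilizer of each orbit representative, equivariant maps $\varphi$ with $\|\varphi\|\to1$ and $\|L\varphi\|\to0$. This uses dominated convergence and the finiteness of the volume. Property (T) follows.

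Now take the trivial representation. The operator $T_i=((q+1)P_i-1)/q$ satisfies
\[
\|T_i\varphi\|^2\le\|\varphi\|^2-\tfrac34\|L_i\varphi\|^2,\qquad\|T_i\varphi-\varphi\|\le\tfrac32\|L_i\varphi\| .
\]
The operator $T_w$ of averaging over chambers at Weyl distance $w$ is the product of the $T_i$ along a reduced word. A reduced word of length $4$ involves all three letters. So if the corresponding product almost preserves the norm of $\varphi$, then $L\varphi$ is small. It follows that on the orthogonal complement of the constants, $\|T_w\|$ decays exponentially in the length of $w$.

Finally, for $x$ of a given type, $A_\lambda1_Z(x)$ is the average of $T_w1_{Z'}$ over the chambers containing $x$. Here $w$ has length at least $|\lambda|-1$, and $Z'$ is the set of chambers whose vertex of the appropriate type lies in $Z$. The set $Z'$ has measure at most $3\sigma(Z)$, and the estimate follows.
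\end{proof}

\subsection{Improving the tails}

For an equivariant map $f$ and $t>0$, let $Z(f,t)$ be the set of vertices $x$ having a neighbour $x'$ with $d(f(x),f(x'))>t$.

\begin{lemma}\label{lem:step}
There are $M\geq 1$ and $\delta_0>0$ with the following property. If $\sigma(Z(f,t))\le\delta\le\delta_0$, then there is an equivariant map $f'$ such that
\[
\sigma\{f'\ne f\}\le M\delta,\qquad\sigma(Z(f',Mt))\le\delta/(2M^2).
\]
\end{lemma}

\begin{proof}
Let $N=q^2+q+1$ and $\eps=1/(40N)$. Let $n$ be a large integer, and put $M=35n$ and $\delta_0=\eps/(6n+6)$. Write $Z=Z(f,t)$. Call a vertex $x$ \emph{good} if $A_\lambda1_Z(x)\le\eps/(n+1)$ for all $\lambda$ with $|\lambda|=n$. By Lemma~\ref{lem:gap} and Chebyshev's inequality, the vertices which are not good, together with their neighbours, have measure at most $K'n^3\theta^n\delta$, where $K'$ does not depend on $n$. We fix $n$ so that this is at most $\delta/(2M^2)$.

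Let $x$ be good and put $S(x)=V_{n\omega_1}(x)$. Take $p,p'\in S(x)$ such that $[x,p]$ and $[x,p']$ start with different edges. These segments are two sides of a unique flat rhombus. The other two sides form a path of $2n$ edges from $p$ to $p'$. If the pair $(p,p')$ is uniformly random, then each vertex of this path is uniformly distributed in some $V_\lambda(x)$ with $|\lambda|=n$. This is the usual regularity of $X$: the number of ways to extend an embedded convex subcomplex of an apartment to a larger finite one depends only on the two shapes (see \cite{BFL,LW}). So the path meets $Z$ with probability at most $2\eps$.

Now let $p,p'\in S(x)$ be independent. Passing through a random third point, whose initial edge differs from theirs, we see that $d(f(p),f(p'))\le4nt$ with probability at least $1-4\eps$. Let $B(x)$ be the set of $p$ for which this holds for at least three quarters of the $p'$. Then $B(x)$ has density at least $1-16\eps$ in $S(x)$, and $f(B(x))$ has diameter at most $8nt$. Let $o(x)$ be the barycenter of $f|_{B(x)}$. It is within $8nt$ of every point of $f(B(x))$.

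Let $x,x'$ be adjacent good vertices, say $x'\in V_{\omega_1}(x)$. Extend $[x,x']$ to a random geodesic edge path of length $n+1$, ending with the vertices $p\in S(x)$ and $p'\in S(x')$. Each of $p,p'$ is uniform on a subset of density at least $1/N$. As $33\eps N<1$, there is such a path with $p\in B(x)\setminus Z$ and $p'\in B(x')$. Hence $d(o(x),o(x'))\le17nt$.

Set $f'(x)=o(x)$ if $x$ is good and $d(f(x),o(x))>9nt$, and $f'(x)=f(x)$ otherwise. Adjacent good vertices have $f'$-images at distance at most $35nt$, which gives the second estimate. If $f'(x)\ne f(x)$, then every segment from $x$ to $B(x)$ meets $Z$, so $\sum_{j=0}^nA_{j\omega_1}1_Z(x)\ge1/2$. By Markov's inequality, this happens on a set of measure at most $2(n+1)\delta\le M\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Take any equivariant map $f_0$ and choose $t_0$ with $\sigma(Z(f_0,t_0))\le\delta_0$. Lemma~\ref{lem:step} gives maps $f_k$ with
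\[
\sigma(Z(f_k,t_k))\le\delta_k,\qquad\sigma\{f_{k+1}\ne f_k\}\le M\delta_k,
\]
where $t_k=M^kt_0$ and $\delta_k=(2M^2)^{-k}\delta_0$. Every orbit has positive mass, so each sequence $f_k(x)$ is eventually constant. The limit $f$ differs from $f_k$ on a set of measure $O(\delta_k)$, whence $\sigma(Z(f,t_k))=O(\delta_k)$. Since $\sum t_{k+1}^2\delta_k<\infty$, the energy of $f$ is finite.
\end{proof}

\section{Superrigidity}\label{sec:super}

\subsection{Harmonic maps are homotheties}

For $f\colon X^{(0)}\to Y$, let $b_f(x)$ be the barycenter of the images of the neighbours of $x$. The map $f$ is \textbf{harmonic} if $f=b_f$.

\begin{theorem}\label{thm:harmonic}
An equivariant harmonic map of finite energy from $X^{(0)}$ to a complete CAT($0$) space is either constant or the restriction of an equivariant homothety defined on $X$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:poincare} to the link of a vertex $x$. The mean squared length of the images of the edges containing $x$ is at most that of the edges of the link. Both quantities have $\sigma$-integral $E(f)<\infty$, because every edge lies in the same number of chambers. So equality holds at every vertex.

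Hence all edges have images of the same length $r$. If $r>0$, the affine extension of $f$ to $X$ multiplies distances by $r$ on every star. It therefore sends geodesics to local geodesics, and these are geodesics.
\end{proof}

\begin{lemma}\label{lem:min}
Let $E_0$ be the infimum of the energies of equivariant maps. For every equivariant $f$ of finite energy and every vertex $x$,
\[
\sigma(\Gamma x)\,d(f(x),b_f(x))^2\le E(f)-E_0 .
\]
\end{lemma}

\begin{proof}
Let $f_1$ be equal to $b_f$ on $\Gamma x$ and to $f$ elsewhere. Let $f'$ be the pointwise midpoint of $f$ and $f_1$. By convexity of the metric,
\[
d(f'(v),f'(v'))^2\le\tfrac12d(f_1(v),f(v'))^2+\tfrac12d(f(v),f_1(v'))^2 .
\]
The two terms on the right have the same integral over the edges. By the variance inequality for barycenters, $E(f')\le E(f)-\sigma(\Gamma x)\,d(f(x),b_f(x))^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

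Fix a vertex $x_*$ and a finite generating set $S$ of $\Gamma$. Put $\delta(y)=\max_{s\in S}d(y,sy)$. By Proposition~\ref{prop:finite} we have $E_0<\infty$. A bound on $E(f)$ bounds the length of the image of each given edge. It therefore bounds $\delta(f(x_*))$ and each distance $d(f(x),f(x_*))$.

\begin{proof}[Proof of (i)]
Let $\mathcal M_k$ be the set of equivariant maps of energy at most $E_0+1/k$. Since the action is not evanescent, the set $\{f(x):f\in\mathcal M_1\}$ is bounded for each $x$. For sufficiently small weights, the sets $\mathcal M_k$ are thus nested, non-empty, bounded, closed and convex in a weighted $\ell^2$-product of copies of $Y$. This product is a complete CAT($0$) space, so the $\mathcal M_k$ have a common point $f$ (see \cite{Mon}). The map $f$ is harmonic by Lemma~\ref{lem:min}, and it is not constant since $\Gamma$ has no fixed point. We conclude by Theorem~\ref{thm:harmonic}.
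\end{proof}

\begin{proof}[Proof of (ii)]
Fix $y_0\in Y$. For every $k$ there is a point $y_k$ such that $\delta(y_k)\le\delta(y_0)$ and $\delta\ge\delta(y_k)/2$ on the ball of radius $k\delta(y_k)$ around $y_k$. Otherwise we could halve $\delta$ indefinitely along a Cauchy sequence starting at $y_0$, whose limit would be a fixed point. Let $\lambda_k=\delta(y_0)/\delta(y_k)$. Then $\Gamma$ acts on the ultralimit $Y_1$ of the spaces $(Y,\lambda_kd,y_k)$, and the displacement function of this action is everywhere at least $\delta(y_0)/2$.

Apply Proposition~\ref{prop:finite} to $Y_1$ and take an energy-minimizing sequence $f_j\colon X^{(0)}\to Y_1$. The group $\Gamma$ acts on the ultralimit $Y'$ of the pointed spaces $(Y_1,f_j(x_*))$, with the same lower bound on displacement. The maps $f_j$ define an equivariant map $f\colon X^{(0)}\to Y'$. It has finite energy by Fatou's lemma. It is harmonic by Lemma~\ref{lem:min}, because barycenters of finite families commute with ultralimits. It is not constant, so Theorem~\ref{thm:harmonic} applies. Finally, $Y'$ is a rescaled limit of $Y$ with respect to the product of the two ultrafilters.
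\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Let $(f_k)$ be an energy-minimizing sequence. Choose $g_k\in\Lambda$ such that the points $g_kf_k(x_*)$ stay in a compact set. By properness, the elements $g_k\rho(s)g_k^{-1}$ with $s\in S$ lie in a finite set. After passing to a subsequence, the homomorphism $g_k\rho g_k^{-1}$ does not depend on $k$. The maps $g_1^{-1}g_kf_k$ then form a $\rho$-equivariant, pointwise bounded, minimizing sequence. A subsequence converges pointwise to a minimizer. This map is harmonic, and it is not constant because $\rho(\Gamma)$ is infinite. Apply Theorem~\ref{thm:harmonic}.
\end{proof}

\section{Non-linearity}\label{sec:nonlinear}

In this section we show that an exotic building does not embed in a rescaled limit of a space of norms, and we deduce Theorem~\ref{thm:nonlinear}.

\subsection{Projective planes of filtrations are Moufang}

Let $W$ be a finite-dimensional vector space over a division ring. A basis of $W$ with a real weight on each basis vector defines a decreasing $\RR$-filtration of $W$. These filtrations form a cone $\mathcal F(W)$, in which each basis gives a Euclidean apartment. The unit sphere of $\mathcal F(W)$ is a spherical building. Let $\Delta$ be the projective plane at infinity of $X$, with edges of length $\pi/3$. The next proof follows the classical description of elations as unipotent maps.

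\begin{proposition}\label{prop:moufang}
If $\Delta$ embeds isometrically in the unit sphere of $\mathcal F(W)$, then $\Delta$ is Moufang.
\end{proposition}

\begin{proof}
Write $F_v$ for the image of a vertex $v$. The image of a line is the spherical midpoint of the images of any two of its points, and dually. The image of a hexagon is an isometrically embedded circle, so it lies in an apartment \cite[Proposition 3.9.1]{KL}. In other words, its six filtrations are split by a common basis.

Fix a line $l$, a point $c\in l$, and two points $p,p'\notin l$ collinear with $c$. We must find an elation with centre $c$ and axis $l$ sending $p$ to $p'$. The antipodal filtrations $F_l$ and $F_p$ define the grading $W=\bigoplus_aF_l^{\ge a}\cap F_p^{\ge-a}$. Likewise, $F_l$ and $F_{p'}$ define a grading. Let $\tau\in\GL(W)$ be the unique map which carries the first grading to the second and induces the identity on $\gr F_l$. Then $\tau F_p=F_{p'}$.

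Let $s$ be a point of $l$. Some hexagon contains $l,s,p$, and some hexagon contains $l,s,p'$. So $F_s$ consists of subspaces which are graded for both gradings. A graded subspace is determined by its image in $\gr F_l$. Hence $\tau F_s=F_s$, and taking midpoints gives $\tau F_{sp}=F_{sp'}$.

Choose $s\ne c$ on $l$, and a basis splitting the hexagon $(s,l,c,cp,p,sp)$. The weights of the basis vectors satisfy $w_c=w_l-w_s$. The map $\tau$ fixes $F_s$ and $F_{cp}$, so it preserves the grading by $w_s$. Since $\tau-1$ strictly increases $w_l$, it strictly increases $w_c$. Thus $\tau$ induces the identity on $\gr F_c$. It also maps $F_{sp}$ to $F_{sp'}$, and both lines are opposite $c$. By the dual of the previous paragraph, $\tau$ fixes $F_m$ for every line $m$ through $c$.

A point outside $l$ and $cp$ is the intersection of a line through $c$ and a line $sp$ with $s\ne c$. By taking midpoints, $\tau$ sends its image to the image of a point. A line not through $c$ joins two points outside $cp$, and a point of $cp$ other than $c$ is the intersection of $cp$ with such a line. So $\tau$ maps the image of $\Delta$ into itself, preserving types. The same holds for $\tau^{-1}$, by exchanging $p$ and $p'$. Hence $\tau$ induces the required elation.
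\end{proof}

\subsection{Proof of Theorem~\ref{thm:nonlinear}}

Let $D$ be a division ring with a non-archimedean absolute value. We may assume that its value group is $\RR_{>0}$. Indeed, we can adjoin central elements $t^a$ for $a\in\RR$, put $|\sum c_at^a|=\max|c_a|e^{-a}$, and pass to the division ring of fractions of the Ore domain $D[t^\RR]$.

Let $\mathcal N(D)$ be the space of splittable ultrametric norms on $D^n$. It is the extended Euclidean building of $\GL_n(D)$, see \cite[\S10.2]{BT72} and \cite{BT84}. The group $\GL_n(D)$ acts transitively on it, and a subgroup is bounded if and only if its orbits are bounded. Each tangent cone is isometric to $\mathcal F(k^n)$, where $k$ is the residue division ring.

For any positive numbers $\lambda_j$, an ultralimit of the spaces $(\mathcal N(D),\lambda_jd)$ is again of the form $\mathcal N(D')$. To see this, let $D'$ be the ring of sequences $(a_j)$ in $D$ with $|a_j|^{\lambda_j}$ bounded, modulo those for which the ultralimit of $|a_j|^{\lambda_j}$ is $0$. This is a division ring with value group $\RR_{>0}$. By transitivity we may take the standard norm as the base point. The Cartan decomposition then passes to the limit and identifies the ultralimit with $\mathcal N(D')$.

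Suppose that $\Gamma\to\GL_n(D)$ is unbounded. Then $\Gamma$ has no fixed point in the completion of $\mathcal N(D)$. By Theorem~\ref{thm:main}(ii), there is a homothety from $X$ to some $\mathcal N(D')$. The Euclidean cone over $\Delta$ embeds isometrically in an asymptotic cone of $X$, and hence in some $\mathcal N(D'')$. Passing to the space of directions at the apex, we see that the hypothesis of Proposition~\ref{prop:moufang} holds. So $\Delta$ is Moufang, contrary to the assumption that $X$ is exotic. This proves the first assertion.

Homomorphisms $\Gamma\to\GL_n(\mathbf C)$ are bounded too. A rescaled limit of the symmetric space of $\GL_n(\mathbf C)$ is a rescaled copy of that space or a Euclidean space. Its geodesics do not branch, so it contains no homothetic copy of $X$.

For (a) we use \cite[Corollary A.3]{BCL}. It applies to a finitely generated group whose finite index subgroups have finite abelianization and have no unbounded Zariski dense homomorphism to an adjoint simple group over a local field. It states that every homomorphism from such a group to $\GL_n(R)$, with $R$ commutative, has finite image. Finite index subgroups of $\Gamma$ are lattices of $X$, so these hypotheses hold by Lemma~\ref{lem:gap} and the above.

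For (b), let $\deg$ be the degree function of the filtration. Since $\gr R$ is a domain, $|a|=e^{\deg a}$ is a non-archimedean absolute value on $R$. It extends to the division ring of fractions. By the first assertion, the matrices in the image of $\Gamma$ have all their entries in one subspace $R_m$. They therefore span a finite-dimensional algebra over the ground field, on which the image of $\Gamma$ acts faithfully by multiplication. This image is finite by (a). \qed

\end{document}
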